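\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\tO}{\tilde O}
\newcommand{\tP}{\tilde P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\avg}{avg}

\title{Symmetry breaking and the final size of the\\ random greedy independent set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bennett conjectured that on a regular uniform hypergraph that is not too sparse, the random greedy independent set algorithm stops when its heuristic trajectory says it should. We decide this for linear hypergraphs. For $r\ge4$ the conjecture is true: on every linear $r$-uniform $D$-regular hypergraph with $N\le D^{O(1)}$ vertices the final size is $(1+o(1))N\big(\frac{\log D}{(r-1)D}\big)^{1/(r-1)}$ with high probability. For $r=3$ it is true up to a polylogarithmic factor, but false even in order of magnitude. On every Latin square of order $n$ the final size has order $\sqrt n\log n$ instead of $\sqrt{n\log n}$, it is not concentrated, and we find its limit law. We also show that, without linearity, the lower bound of Bennett and Bohman can be too small by a factor $N^{1-\gamma}$ for any $\gamma>0$.
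\end{abstract}

\section{Introduction}

Let $\cH$ be an $r$-uniform $D$-regular hypergraph on a set $V$ of $N$ vertices, where $r\ge3$. The random greedy algorithm builds a set $S\subseteq V$ one vertex at a time. Each new vertex is uniform among those whose addition creates no edge inside $S$, and the algorithm stops at a maximal independent set. We ask how large this set is.

The best known instance is the $H$-free process. Bohman \cite{Bo} found the order of the final size of the triangle-free process. Its asymptotic value was found by Bohman and Keevash \cite{BK2} and by Fiz Pontiveros, Griffiths and Morris \cite{FGM}. For strictly $2$-balanced $H$, Bohman and Keevash \cite{BK1} proved a lower bound, and a recent preprint of He \cite{He} announces an upper bound of the same order. Bennett and Bohman extended the lower bound to a general setting. Write $\Delta_\ell$ for the maximum degree of an $\ell$-set, and $\Gamma$ for the maximum number of $(r-1)$-sets that form an edge with each of two given vertices.

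\begin{theorem}[\cite{BB}]\label{thm:BB}
Fix $r\ge3$ and $c>0$. If $D>N^c$, $\Gamma<D^{1-c}$ and $\Delta_\ell<D^{\frac{r-\ell}{r-1}-c}$ for $2\le \ell\le r-1$, then with high probability (w.h.p.) the final set has size $\Omega\big(N(\log N/D)^{1/(r-1)}\big)$.
\end{theorem}

They speculated that this is the true order for a broad class of hypergraphs. In his paper on the sum-free process, Bennett \cite[Conjecture 3.1]{Be} made a sharper conjecture, intended for all hypergraphs that are almost uniform, almost regular and not too sparse. It says that the algorithm stops, asymptotically, at the step where the heuristic number of available vertices falls to the number of chosen ones. In our notation the predicted size is $(1+o(1))i^*$, where
\[
i^*:=N\left(\frac{\log D}{(r-1)D}\right)^{1/(r-1)}.
\]
Nie and Verstra\"ete \cite{NV} analyzed the algorithm when the girth is large in terms of $D$, which forces $\cH$ to be very sparse. We know of no earlier upper bound near $i^*$ for a general class of hypergraphs with $N\le D^{O(1)}$.

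We decide the conjecture for \emph{linear} hypergraphs, in which two edges share at most one vertex. Let $P$ be the $V\times V$ matrix with $P(u,v)=1/((r-1)D)$ if $u\ne v$ lie in a common edge, and $P(u,v)=0$ otherwise. It is symmetric and stochastic. Since $(r-1)DP+DI=\sum_{e}\mathbf 1_e\mathbf 1_e^T$, its least eigenvalue satisfies $\lambda_{\min}(P)\ge-1/(r-1)$.

\begin{theorem}\label{thm:main}
Fix $r\ge 3$ and $K,c>0$. Let $\cH$ be linear, $r$-uniform and $D$-regular, with $N\le D^K$ and $D\to\infty$.
\begin{enumerate}
\item[(a)] If $r\ge4$, or if $r=3$ and $\lambda_{\min}(P)\ge-\frac12+c$, then w.h.p.\ the final size is $i^*+o(ND^{-1/(r-1)})$.
\item[(b)] If $r=3$, then w.h.p.\ the final size lies between $(1-o(1))i^*$ and $ND^{-1/2}\log^{O(1)}D$.
\end{enumerate}
\end{theorem}

Part (a) covers every Steiner system $S(2,r,n)$. It also covers the hypergraph of triangles of $K_n$, where $\lambda_{\min}(P)=-1/(n-2)$, and so recovers the final edge count of \cite{BK2,FGM}.

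The eigenvalue condition for $r=3$ cannot be dropped. View a Latin square of order $n$ as a $3$-partite hypergraph on its rows, columns and symbols. It is linear, with $N=3n$ and $D=n$, so $i^*=\Theta(\sqrt{n\log n})$.

\begin{theorem}\label{thm:latin}
For any sequence of Latin squares of order $n\to\infty$, the final set satisfies
\[
\frac{|S|}{\sqrt n\,\log n}\ \longrightarrow\ \frac{\sqrt\pi}{4}\,(W_1-W_2)(W_1-W_3)
\]
in distribution, where $W_1\ge W_2\ge W_3$ are the order statistics of three independent standard normal variables. W.h.p.\ all but $o(|S|)$ elements of $S$ lie in one vertex class.
\end{theorem}

One instance is the sum-free process run on the elements of $\mathbb Z_{8n}$ congruent to $1$, $3$ or $4$ modulo $8$. (The process on all of $\mathbb Z_{2n}$, studied in \cite{Be}, has a non-linear hypergraph and is not covered here.) With larger codegrees the failure can be almost as large as possible.

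\begin{theorem}\label{thm:poly}
For every $\gamma>0$ there are $c>0$ and arbitrarily large $3$-uniform regular hypergraphs satisfying the hypotheses of Theorem~\ref{thm:BB} for which $N(\log N/D)^{1/2}\le N^\gamma$, but w.h.p.\ the final size is at least $N^{1-\gamma}$.
\end{theorem}

The closest methods come from random greedy \emph{matching}. To find the final size of triangle removal, Keevash \cite{Ke} and OpenAI \cite{OA} freeze the process shortly before its end and study survival equations on a tree. We borrow this plan for the last stage. Keevash's general theorem assumes that the semigroup generated by $-P$ grows at most polynomially. He also identifies the unstable eigenvalue $-1/2$ of tripartite hypergraphs, and excites it by making the degrees unequal. Here we allow exponential growth, and in our examples, which are exactly regular, the instability is excited by the randomness of the algorithm itself. In the first stage we average errors over short walks, as is done with longer walks in \cite{BK2,FGM}. Our main new tool is an operator norm estimate that is maintained through the process. It makes walks of length two sufficient.

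\section{The Algorithm and Associated Random Variables}

Until Section~\ref{sec:poly}, $\cH$ is linear and $N\le D^K$. Put
\[
k=r-1,\quad L=\log D,\quad p=D^{-1/k},\quad q=q(x)=e^{-x^k},\quad \eps=p/q,\quad \delta=\sqrt\eps .
\]
Every row of $P$ has Euclidean norm at most $D^{-1/2}\le p$.

A vertex is \emph{open} if it can be added to $S$, and $Q$ is the set of open vertices. We run the algorithm in continuous time $x\ge0$, choosing each open vertex at rate $\eps(x)$. For $1\le j\le k$, an edge has \emph{type $j$} if it consists of $j+1$ open and $k-j$ chosen vertices. For $v\in Q$ let $Z_j(v)$ count the edges of type $j$ at $v$. Let $C(v)$ be the set of open vertices joined to $v$ by an edge of type $1$, and $C[v]=C(v)\cup\{v\}$. Choosing $w$ removes exactly $C[w]$ from $Q$.

Define symmetric matrices $R_j$ by $R_j(u,v)=\eps^j/\big(j\binom kj\big)$ if $u\neq v$ are open and lie in an edge of type $j$, and $R_j(u,v)=0$ otherwise. Write $\Pi_U$ for the coordinate projection onto $U$ and $B[U]=\Pi_UB\Pi_U$. Set
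\[
d_j=R_j\mathbf 1=\eps^jZ_j\Big/\binom kj,\qquad y_j=d_j-x^{k-j},\qquad \tP=P[Q]/q,\qquad E_j=R_j-x^{k-j}\tP .
\]
Thus $\eps|C(v)|=kd_1(v)$, and $y_j$ and $E_j$ vanish at time $0$. Symbols with index $k+1$ will only occur with coefficient zero.

For a process $X$, let $\Delta_wX$ be its jump if the open vertex $w$ is chosen now. Its \emph{drift} is $\cD X=X'+\eps\sum_{w\in Q}\Delta_wX$, where $X'$ is the derivative between jumps. A variable attached to an open vertex $v$, such as $y_j(v)$ or the row $R_j(v,\cdot)$, is frozen just before $v$ leaves $Q$. So for such a variable $\Delta_w=0$ when $w\in C[v]$.

\section{Heuristically anticipating the trajectories}

Suppose that each vertex $v$ were in $S$ independently with probability $pX_v$. We would expect
\[
X_v'=q^{-1}\exp\Big(-\frac1D\sum_{e\ni v}\prod_{w\in e\setminus v}X_w\Big).
\]
The solution $X_v=x$ gives $|S|\approx Npx$, $|Q|\approx Nq$ and $R_j\approx x^{k-j}\tP$. Stopping at $q\approx p$ gives $i^*$.

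A perturbation along an eigenvector of $P$ with eigenvalue $-\mu$ grows like $q^{-\mu}$. Early random fluctuations, averaged over a neighborhood, have size $(Dp)^{-1/2}=p^{(k-1)/2}$. They stay negligible unless $k=2$ and $\mu\approx1/2$. In that case they have size $\delta$ at time $x$, and change the probability of being open by a factor $e^{\Theta(x\delta)}$. So the symmetry should break at $q\approx px^2$. In a Latin square about $\sqrt n\log n$ vertices are still open then, and one class takes over.

We now define the linear response exactly. Let $\mathsf m_w(x)=\mathbf 1_{w\in S(x)}-\int_0^x\eps\mathbf 1_{w\in Q}\,dz$, a martingale, and put
\begin{equation}\label{eq:sigma}
\sigma(x)=\frac1p\int_0^xe^{-(x^k-z^k)P}P\,d\mathsf m(z),\qquad g_j=(k-j)x^{k-j-1}\sigma-jkx^{2k-j-1}P\sigma .
\end{equation}
These are functions on all of $V$, and $g_j$ is our prediction for local averages of $y_j$. Since $\cD\sigma=-kx^{k-1}P\sigma$, differentiation gives
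\begin{equation}\label{eq:gdrift}
\cD g_j=(k-j)g_{j+1}-jkx^{k-j}Pg_1 .
\end{equation}

\section{Proof Overview}

Let $a$ be a large constant and let $b\ge4a$ be a constant. Put $\eta=L^a\delta$ and define $x_1$ by $\eps(x_1)=L^{-b}$. For $x\le x_1$ we have $\eta\le L^{-a}$ and $\eta^2\le\delta$. We write $\tO(f)$ for $O(L^Cf)$, where $C$ \emph{does not depend on $b$}, and in Sections~\ref{sec:prelim}--\ref{sec:d} does not depend on $a$ either. For a function on vertices the bound is pointwise. Matrix norms are operator norms. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $D^{-\omega(1)}$, so union bounds over $D^{O(1)}$ events are free.

\begin{theorem}\label{thm:track}
Let $U\subseteq V$ with $|U|\ge D$. For every sufficiently large $b$, w.v.h.p.\ the following hold for all $x\le x_1$ and all $j$:
\begin{gather*}
y_j=\tO(\delta)\ \text{ and }\ R_k^2(y_j-g_j)=\tO(\eps)\ \text{ on }Q,\qquad \|E_j\|=\tO(\delta),\\
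\lambda_{\min}(\tP)\ge\lambda_{\min}(P)-o(1),\qquad |Q\cap U|=(1+\tO(\delta))q|U|,\qquad |S|=Np(x+\tO(\delta)).
\end{gather*}
\end{theorem}

The final size lies between $|S(x_1)|$ and $|S(x_1)|+|Q(x_1)|$, so this gives Theorem~\ref{thm:main}(b).

To prove Theorem~\ref{thm:track}, let $T$ be the minimum of $x_1$ and the first time that one of the following fails.
\begin{enumerate}
\item[(i)] $|y_j(v)|\le\eta$ for all $j$ and all $v\in Q$.
\item[(ii)] For distinct $u,w\in V$, at most $L^4$ pairs of distinct edges $e\ni u$, $e'\ni w$ meet in a vertex $z\notin\{u,w\}$ and have $(e\setminus\{u,z\})\cup(e'\setminus\{w,z\})\subseteq S$.
\end{enumerate}
Condition (ii) implies $|C[u]\cap C[w]|\le L^4+2$ for distinct open $u,w$. In Sections~\ref{sec:prelim}--\ref{sec:d} we work up to time $T$ and show that $T=x_1$ w.v.h.p. Once an estimate is known to hold w.v.h.p., later martingales are also stopped when it first fails. Sections~\ref{sec:surv} and~\ref{sec:end} treat the rest of the process and prove Theorems~\ref{thm:main}(a) and~\ref{thm:latin}. Section~\ref{sec:poly} proves Theorem~\ref{thm:poly} and is independent of the others.

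\section{Preliminaries}\label{sec:prelim}

We use Tropp's matrix form \cite{Tr} of Freedman's inequality \cite{Fr}. Suppose an $m\times m'$ matrix martingale starts at $0$ and has increments of norm at most $B$, and both its predictable quadratic variations have norm at most $v$. Then its norm ever reaches $t$ with probability at most $(m+m')\exp\big(-t^2/(2v+2Bt/3)\big)$. Discretizing time and using $x_1\le L$ gives the following.

\begin{lemma}\label{lem:F}
Let $X$ be a scalar, vector or symmetric matrix process of dimension $D^{O(1)}$. Suppose $\|\Delta_wX\|\le B$ and $\eps\sum_w\|\Delta_wX\|^2\le B^2$; for matrices, $\eps\|\sum_w(\Delta_wX)^2\|\le B^2$ may replace the second condition. Then w.v.h.p.\ $\|X(x)-X(0)-\int_0^x\cD X\|=\tO(B)$ throughout.
\end{lemma}

By applying the lemma on a grid of times we may let $B$ be a multiple of $\delta(x)$ or $\eps(x)$. The next lemma is of a standard kind; compare \cite{BK1,BB}.

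\begin{lemma}\label{lem:joint}
Let $A,B\subseteq V$ be disjoint with $|A|+|B|\le L^3$. Then $\Pr(A\subseteq S(T))\le2(px_1)^{|A|}$ and
\[
\Pr(A\subseteq S(x),\ B\subseteq Q(x),\ x\le T)\le2(px)^{|A|}q(x)^{|B|}.
\]
Moreover, w.v.h.p.\ (ii) holds at time $T$.
\end{lemma}

\begin{proof}
By (i), (ii) and inclusion--exclusion, a set of $m\le L^3$ open vertices loses a member at rate at least $mkz^{k-1}-\tO(\eta)$ at time $z$. Prescribe the times $x_w$ at which the vertices $w\in A$ are chosen. The event then has density at most $2q(x)^{|B|}\prod_{w\in A}\eps(x_w)q(x_w)=2q(x)^{|B|}p^{|A|}$. Integration gives both bounds.

For given $u,w$ there are at most $kD$ candidate pairs in (ii). Each requires a set of $2k-2$ vertices to be chosen, and by linearity each such set meets at most $4k^2$ others. Let $m=\lceil L^2\rceil$. If (ii) fails for $u,w$, then $S(T)$ contains at least $(L^4/2)^m$ ordered $m$-tuples of disjoint such sets. The expected number of these tuples is at most $2(kD(px_1)^{2k-2})^m=O(L^2)^m$. Apply Markov's inequality.
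\end{proof}

The entries of $R_j$ are at most $\eps^j$ and its row sums are $\tO(1)$. Hence $(R_iR_j)(v,w)=\tO(\eps^2)$ for $v\ne w$, where the case $i=j=1$ uses (ii). The diagonal entries are $\tO(\eps)$. It follows that
\begin{equation}\label{eq:two}
\|(R_iR_j)(v,\cdot)\|_2=\tO(\eps),\qquad \sum_{u\in C[w]}R_j(v,u)=R_j(v,w)+\frac k\eps(R_jR_1)(v,w)=\tO(\eps)\quad(v\ne w).
\end{equation}

Consider an edge $e$ of type $j$ at $v$. It loses this type, with $v$ staying open, at rate
\begin{equation}\label{eq:loss}
\eps\Big|\bigcup_{u\in e\cap Q\setminus v}C[u]\setminus C[v]\Big|=\sum_{u\in e\cap Q\setminus v}kd_1(u)+\tO(\eps).
\end{equation}
An edge of type $j+1$ acquires type $j$ whenever one of its open vertices is chosen: by linearity, this choice closes no other vertex of the edge. One choice creates at most one such edge at $v$. As $\eps'=kx^{k-1}\eps$, we obtain
\begin{equation}\label{eq:row}
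\begin{gathered}
\cD R_j(v,u)=(k-j)R_{j+1}(v,u)+\tO(\eta)R_j(v,u),\\
\sum_u|\Delta_wR_j(v,u)|=\tO(\eps),\qquad \eps\sum_{w,u}|\Delta_wR_j(v,u)|=\tO(1).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:prod}
Let $f(u)$ be scalar or vector processes with $\|f(u)\|\le F$ and $\|\Delta_wf(u)\|\le\delta F$ for all open $u,w$. Then at each open vertex
\[
\cD(R_jf)=(k-j)R_{j+1}f+R_j\cD f+\tO(\eta F),\qquad \Delta_w(R_jf)=R_j\Delta_wf+\theta_w,
\]
where $\|\theta_w\|=\tO(\delta F)$ and $\sum_w\|\theta_w\|^2=\tO(F^2)$. In particular $R_jf$ satisfies the hypotheses with $\tO(F)$ in place of $F$.
\end{lemma}

\begin{proof}
Work at $v$. For $w\notin C[v]$ we have $\theta_w=(\Delta_wR_j)(f+\Delta_wf)$. By \eqref{eq:row} these terms are $\tO(\eps F)$, and their norms sum to $\tO(F/\eps)$. For the $\tO(1/\eps)$ vertices $w\in C[v]$ we have $\theta_w=-R_j\Delta_wf=\tO(\delta F)$. This gives the claims about jumps. Finally,
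\[
\cD(R_jf)=(\cD R_j)f+R_j\cD f+\eps\sum_{w\notin C[v]}(\Delta_wR_j)\Delta_wf-\eps\sum_{w\in C[v]}R_j\Delta_wf ,
\]
and the last two terms are $\tO(\delta F)$.
\end{proof}

\section{Tracking the $R$ matrices}

We first show that restriction to $Q$ shrinks a matrix as a random restriction would.

\begin{lemma}\label{lem:sample}
Fix an interval $[x',x'']$ and let $B$ be a symmetric matrix on $Q(x')$, determined at time $x'$. Suppose that throughout the interval $\frac{q(x')}{q(x)}\|B\Pi_{C[w]}\|\le\beta$ for all open $w$. Then w.v.h.p., throughout the interval,
\[
\frac{q(x')}{q(x)}\|B[Q(x)]\|\le(1+o(1))\|B\|+\tO(\beta).
\]
\end{lemma}

\begin{proof}
Replacing $B$ by $(B^2)^{1/2}$ preserves the hypothesis and $\|B\|$, and does not decrease the left side. So assume $B\succeq0$. The left side is then the norm of $X=\frac{q(x')}{q(x)}B^{1/2}\Pi_QB^{1/2}$. We have $0\preceq-\Delta_wX\preceq\beta I$. Each open vertex is removed at rate $kx^{k-1}+O(\eta)$, so $-\eps\sum_w\Delta_wX$ lies between $(kx^{k-1}\pm O(\eta))X$ in the semidefinite order. Hence $\|\cD X\|=O(\eta)\|X\|$ and $\eps\sum_w(\Delta_wX)^2\preceq\tO(\beta)X$.

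Stop when $\|X\|$ reaches $m=2\|B\|+L^C\beta$. Lemma~\ref{lem:F} gives
\[
\|X\|\le\|B\|+\tO(\eta m+\sqrt{\beta m})\le\|B\|+m/L+\tO(\beta),
\]
with constants independent of $C$. For large $C$ this is less than $m$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:spec}
W.v.h.p.\ $\|E_j\|=\tO(\eta)$ for all $j$, and $\lambda_{\min}(\tP)\ge\lambda_{\min}(P)-o(1)$.
\end{lemma}

\begin{proof}
Let $U=C[w]$. The Frobenius norm gives $\|P\Pi_U\|/q\le\eps|U|^{1/2}=\tO(\delta)$. Applying Lemma~\ref{lem:sample} on $[0,x_1]$ to the negative part of $P$ proves the second claim.

For the first, divide time into stages over which $x^k$ increases by a constant $\kappa\ge1$. Consider a stage starting at $x'$. We check that Lemma~\ref{lem:sample} applies to $B=E_l(x')$ with $\beta=\tO(\delta)$. It suffices to show $\|R_l(x')\Pi_U\|=\tO(\delta)$ when $U=C[w]$ is taken at any time in the stage. For $l\ge2$ use the Frobenius norm. For $l=1$, row $w$ has norm $\tO(\delta)$. By (ii) every other row has $\tO(1)$ nonzero entries in $U$, and so has sum $\tO(\eps)$. The column sums are $\tO(1)$, and Schur's test applies.

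Now consider the matrix $\frac{q(x)}{q(x')}E_j(x)$, with the entry $(u,v)$ frozen just before $u$ or $v$ leaves $Q$. An edge of type $j$ through $u,v$ has $j-1$ further open vertices, and the weight $q\eps^j$ grows at rate $(j-1)kx^{k-1}$. As in \eqref{eq:row}, the drift is therefore $(k-j)\frac{q(x)}{q(x')}E_{j+1}$ plus a symmetric matrix with absolute row sums $\tO(\eta)$. By the second line of \eqref{eq:row}, both the jumps and $\eps$ times the sum of their squares have absolute row sums $\tO(\eps)$. So the martingale part has norm $\tO(\delta)$. Restrict the resulting integral equations on $[x',x]$ to $Q(x)$ and solve them by downward induction on $j$. Up to an error of norm $\tO(\eta)$,
\[
E_j(x)=\sum_{l\ge j}\binom{k-j}{l-j}(x-x')^{l-j}\,\frac{q(x')}{q(x)}E_l(x')[Q(x)] .
\]
Since $x-x'\le\kappa^{1/k}$, Lemma~\ref{lem:sample} yields
\[
\max_j\|E_j(x)\|\le2^{k+1}\kappa\max_j\|E_j(x')\|+\tO(\eta).
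\]
Over a full stage $\eta$ grows by the factor $e^{\kappa/2}$. Choose $\kappa$ with $e^{\kappa/2}\ge2^{k+2}\kappa$. Then the errors from earlier stages form a geometric series with sum $\tO(\eta)$.
\end{proof}

\begin{lemma}\label{lem:g}
Put $A_j=R_j-x^{k-j}P$. W.v.h.p.\ $\sigma=\tO(\delta)$ on $V$, and for all $v\in Q$,
\[
\|(A_jP)(v,\cdot)\|_2=\tO(\eta p),\qquad (A_jg_1)(v)=\tO(\eta\delta).
\]
\end{lemma}

\begin{proof}
Suppose $f$ is defined on all of $V$, has zero drift, and satisfies the bounds of Lemma~\ref{lem:prod} everywhere with $F$ independent of time. Then $A_jf$ starts at $0$, has drift $(k-j)A_{j+1}f+\tO(\eta F)$, and has jumps $A_j\Delta_wf+\theta_w$ with $\theta_w$ bounded as in that lemma. By Lemma~\ref{lem:F} and downward induction on $j$,
\begin{equation}\label{eq:comp}
\text{if }\ \eps\sum_w\|A_j\Delta_wf\|^2=\tO(\eta^2F^2)\text{ on $Q$ for all }j,\ \text{ then }\ A_jf=\tO(\eta F)\text{ on }Q.
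\end{equation}
Taking the constant vectors $f(u)=P(u,\cdot)/p$ proves the bound on $A_jP$.

Fix $X\le x_1$ and consider the martingale $\sigma^X(x)=e^{-tP}\sigma(x)$ for $x\le X$, where $t=X^k-x^k$. Its jumps are the columns of $Pe^{-tP}/p$. We have $\|e^{-tP}\|\le e^{t/2}=\delta(X)/\delta(x)$, so the rows of this matrix have norm at most $\delta(X)/\delta(x)$. Also $Pe^{-tP}=P+P\phi(P)P$, where $\phi(z)=(e^{-tz}-1)/z$ and $\|\phi(P)\|\le te^{t/2}$. So the entries of $Pe^{-tP}/p$ are $\tO(pe^{t/2})=\tO(\delta(x)\delta(X))$. Lemma~\ref{lem:F} gives $\sigma^X=\tO(\delta(X))$.

By the bound on $A_jP$, \eqref{eq:comp} now applies to $f=\sigma^X$ and $f=P\sigma^X$ with $F=\tO(\delta(X))$. Let $X$ range over a grid of mesh $1/D$. If $X$ is the first grid point after $x$, then $\sigma(x)=\sigma^X(x)+\tO(1/D)$. The remaining claims follow.
\end{proof}

\section{Tracking the $d$ variables}\label{sec:d}

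Summing \eqref{eq:loss} over edges gives $\cD y_j=(k-j)y_{j+1}-jkR_jy_1+\tO(\eps)$. Put $f_j=y_j-g_j$ on $Q$, so that $f_j=\tO(\eta)$. The jumps of $g_j$ are $\tO(p)$, so freezing changes its drift by $\tO(p)$. By \eqref{eq:gdrift} and Lemma~\ref{lem:g},
\begin{equation}\label{eq:fdrift}
\cD f_j=(k-j)f_{j+1}-jkR_jf_1+\tO(\eta^2).
\end{equation}

Next we study the matrix of jumps $J_j(v,w)=\Delta_wf_j(v)$ on $Q\times Q$. By \eqref{eq:row} and \eqref{eq:sigma}, its entries are $\tO(\eps)$ and its rows have norm $\tO(1)$. We claim that
\begin{equation}\label{eq:J}
J_j=J_j'+J_j'',\quad\text{where $\|J_j'\|=\tO(\eta/\eps)$ and each row of $J_j''$ has norm $\tO(\eta)$.}
\end{equation}
Counting created and destroyed edges gives, for $w\ne v$,
\[
\Delta_wy_j(v)=\eps^{-1}\big[(k-j)R_{j+1}-jkR_jR_1\big](v,w)+\theta(v,w).
\]
By \eqref{eq:two} the error $\theta(v,w)$ is $\tO(\eps)$. It arises only if $w\in C(v)$, or if an edge of type $j$ at $v$ contains $w$ or meets $C(w)$ twice. Each edge does this for $\tO(1)$ vertices $w$. So $\sum_w|\theta(v,w)|=\tO(1)$, and the rows of $\theta$ have norm $\tO(\delta)$. The case $w=v$ contributes a diagonal matrix of norm $\tO(1)$. Subtracting the jumps of $g_j$ from the main term leaves, on $Q\times Q$,
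\[
\eps^{-1}\big[(k-j)E_{j+1}-jkR_jE_1\big]-jkx^{k-1}A_jP/p .
\]
Now \eqref{eq:J} follows from Lemmas~\ref{lem:spec} and~\ref{lem:g}.

Put $u_{hij}=R_hR_if_j$. Two applications of Lemma~\ref{lem:prod} to \eqref{eq:fdrift} give
\[
\cD u_{hij}=(k-h)u_{h+1,i,j}+(k-i)u_{h,i+1,j}+(k-j)u_{h,i,j+1}-jkR_hu_{ij1}+\tO(\eta^2).
\]
They also show that the jumps of $u_{hij}(v)$ are $\tO(\delta\eta)$, and that as a vector indexed by $w$ they are within distance $\tO(\eta)$ of $(R_hR_iJ_j)(v,\cdot)$. This row has norm $\tO(\eta)$ by \eqref{eq:two} and \eqref{eq:J}. Hence the martingale part of $u_{hij}(v)$ is $\tO(\delta\eta)$.

Let $\hat x=\max(x,1)$, and let $m(x)$ be the maximum of $|u_{hij}(v)|/(j\hat x^{3k-h-i-j})$ over $h,i,j$ and $v\in Q(x)$. The denominators are nondecreasing, and the row sums of $R_h$ are at most $(1+\eta)\hat x^{k-h}$. Therefore
\[
m(x)\le\tO(\eta(x)^2)+\int_0^x\big((1+\eta)k\hat z^{k-1}+O(1/\hat z)\big)m(z)\,dz .
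\]
The Gr\"onwall factor from $z$ to $x$ is $\tO(e^{x^k-z^k})=\tO(\eta(x)^2/\eta(z)^2)$. This matches the growth of the error term, and so
\begin{equation}\label{eq:level2}
R_hR_if_j=\tO(\eta^2).
\end{equation}

We now undo the two averages. The variable $R_if_j$ has martingale part $\tO(\delta)$, and by \eqref{eq:level2} its drift is $(k-i)R_{i+1}f_j+(k-j)R_if_{j+1}+\tO(\eta^2)$. As $\eta^2\le\delta$, downward induction on $i+j$ gives $R_if_j=\tO(\delta)$. In the same way \eqref{eq:fdrift} gives $f_j=\tO(\delta)$, and hence $y_j=\tO(\delta)$. The constants do not depend on $a$, so for large $a$ we get $|y_j|\le\eta/2$ up to and including time $T$. With Lemma~\ref{lem:joint}, this shows that $T=x_1$ w.v.h.p.

Finally, $|Q\cap U|/(q|U|)$ has relative drift $O(\eta)$ and jumps $\tO(1/(pD))=\tO(\eps)$. While it is at most $2$, its absolute jumps sum to $\tO(1/\eps)$. Also $|S|/(Np)$ has drift $|Q|/(Nq)$ and nonnegative jumps at most $p$. Lemma~\ref{lem:F} gives the last two estimates of Theorem~\ref{thm:track}. Fixing $a$ and absorbing it into the $\tO$ notation completes the proof. \qed

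\section{Tracking the survival probabilities}\label{sec:surv}

Fix $b$ so large that all the terms $\tO(\delta)$ below, and their integrals, are $o(1)$ for $x\le x_1$. Bounds written $L^{O(1)}$ or $O(\cdot)$ may depend on $b$. We go back to an earlier time $x_0$, defined by
\[
\eps(x_0)=1/M,\qquad M=\exp(\log^4L),\qquad\text{and we put}\qquad Y=Mx_0^{k-1}.
\]
We write $q_0,\delta_0,Q_0$ for the values at $x_0$. From now on $Z_j,y_j,g_j,R_j,E_j,\tP$ are also taken at $x_0$. Let $\cH_0$ be the hypergraph on $Q_0$ with edges $e\cap Q_0$, where $e$ has one of the types $1,\dots,k$. By Theorem~\ref{thm:track},
\begin{equation}\label{eq:Z}
Z_j(v)=O(Y^jL^{1-j}),
\end{equation}
so its degrees are at most $D_0:=M^{k+1}$. Let $\rho=\lceil\log^3D_0\rceil$, and note that $D_0^\rho=D^{o(1)}$. Call $v$ \emph{tree-like} if the edges of $\cH_0$ meeting the ball of radius $\rho$ about $v$ contain no Berge cycle.

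\begin{lemma}\label{lem:tree}
W.h.p.\ all but $D^{-1/(2k)}|Q_0|$ vertices of $Q_0$ are tree-like.
\end{lemma}

\begin{proof}
Any other vertex is within distance $O(\rho)$ of a cycle of length $O(\rho)$. Let $e_1,e_2,\dots$ be the corresponding edges of $\cH$; they lie in $S(x_0)\cup Q_0$. Let $f$ be the first of them that meets the union of its predecessors in at least two vertices.

If $f$ has a new vertex, keep $f$ and its predecessors. Otherwise let $e_h$ be the last edge to introduce a vertex of $f$, and keep $e_1,\dots,e_h$. In this case the other $k\ge2$ vertices of $f$ precede $e_h$, by linearity. They determine $f$, and leave $O(1)$ choices for $e_h$.

In both cases we have a path of $i=O(\rho)$ edges on $ki+1$ vertices, followed by an edge that has a new vertex and can be selected in $\rho^{O(1)}$ ways. By Lemma~\ref{lem:joint}, on $T\ge x_0$ the expected number of these configurations is at most $\sum_iN(rD)^i\rho^{O(1)}(2q_0)^{ki+2}=Nq_0\,pD^{o(1)}$. Each accounts for $D^{o(1)}$ vertices. Apply Markov's inequality.
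\end{proof}

We condition on a history up to $x_0$ that satisfies Theorem~\ref{thm:track} and Lemma~\ref{lem:tree}, and given which Theorem~\ref{thm:track} fails later with probability at most $1/D$. W.h.p.\ the history is of this kind. Use the new time $\tau=\int_{x_0}^x\eps\,dz\le\eps(x)$, and let $\tau_1$ correspond to $x_1$. Each $v\in Q_0$ has an independent exponential clock of rate $1$. When it rings, $v$ is chosen unless the other vertices of some edge of $\cH_0$ at $v$ have all been chosen.

Let $s_v(\tau)$ be the probability that $v$ is chosen by time $\tau$. Then $s_v'(\tau)$ is the probability that $v$ is open, and is nonincreasing. Theorem~\ref{thm:track} gives the rate at which $v$ is removed, so
\begin{equation}\label{eq:apriori}
s_v'=(1+\tO(\delta))\,q(x)/q_0,\qquad Ms_v=(1+\tO(\delta))(x-x_0)\qquad(\tau\le\tau_1).
\end{equation}
In particular $s_v'(\tau_1)$ and $s_v(1)$ are at most $L^{O(1)}/M$. Put
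\[
\lambda_v(s)=\sum_{v\in e\in\cH_0}\ \prod_{w\in e\setminus v}s_w ,
\]
which is at most $L^{O(1)}$ for $\tau\le1$. The recursion in the next proof is the usual one for greedy algorithms on trees; see \cite{GG,NV}.

\begin{lemma}\label{lem:cavity}
Let $\tau\le1$. For tree-like $v$,
\[
s_v'(\tau)=\big(1+O(M^{-1+o(1)})\big)\exp\big(-\tau-\lambda_v(s(\tau))\big).
\]
For any $U\subseteq Q_0$, the number of open vertices in $U$ at time $\tau$ has variance $|Q_0|^2M^{-\omega(1)}$.
\end{lemma}

\begin{proof}
Root the ball at $v$. Declare the vertices of depth $\rho$ to be \emph{possible} and not \emph{certain}. Working upwards, call $u$ possible (respectively, certain) if it has no child edge whose other vertices all ring before $u$ and are certain (respectively, possible). A vertex that rings before its parent cannot be blocked by its parent edge. By induction, for such vertices and for the root, certain implies chosen and chosen implies possible. It follows that every chosen vertex is possible, and that a certain vertex can only be blocked by its parent edge.

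Let $\alpha_u^+(\tau)$ and $\alpha_u^-(\tau)$ be the probabilities that $u$ rings by time $\tau$ and is possible or certain, respectively. By independence,
\[
\alpha_u^\pm(\tau)=\int_0^\tau e^{-t}G_u^\pm(t)\,dt,\qquad G_u^\pm=\prod_{\text{child edges }e}(1-\pi_e^\mp),\qquad\pi_e^\pm=\prod_{w\in e\setminus u}\alpha_w^\pm ,
\]
and $e^{-\tau}G_v^-\le s_v'\le e^{-\tau}G_v^+$. Let $\gamma_h(\tau)$ be the supremum of $1-\alpha_u^-(t)/\alpha_u^+(t)$ over $0<t\le\tau$ and $u$ of depth $\rho-h$. Take $u$ of depth $\rho-h-1$ and $t\le1$. Since $1-\pi_e^+\ge1/3$,
\[
\log(G_u^+/G_u^-)\le3k\gamma_h\sum_e\pi_e^+\le3k\gamma_h\min\{D_0t,\ \log(1/G_u^-)\}.
\]
If $\gamma_h\le1/(6k)$, this implies $\log(1/G_u^-)\le2\log(1/G_u^+)$. Otherwise $G_u^+\le6k\gamma_hG_u^+$. Since $G\log(1/G)\le G\log D_0+1/D_0$, in both cases
\[
G_u^+-G_u^-=O(\gamma_h)\min\{D_0t,\ G_u^+\log D_0+1/D_0\}.
\]
The function $G_u^+$ is nonincreasing and at least $1-D_0t$. So $\alpha_u^+(t)$ is both $\Omega(tG_u^+(t))$ and $\Omega(\min\{t,1/D_0\})$. Hence
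\[
\gamma_{h+1}(\tau)\le O(\log D_0)\int_0^\tau\min\{D_0,1/t\}\,\gamma_h(t)\,dt .
\]
Iteration gives $\gamma_h(1)\le O(\log^2D_0)^h/h!$, which is $M^{-\omega(1)}$ for $h\ge\rho-1$.

Let $w$ be a child of $v$ in the edge $e$. If $w$ is certain, rings by time $1$ and is not chosen, then $v$ was chosen earlier. So $v$ rings by time $1$ and is possible in the tree with $e$ deleted. This event is independent of the subtree at $w$ and has probability at most $3\alpha_v^+(1)\le4s_v(1)$. Thus $(1-4s_v(1))\alpha_w^-\le s_w\le\alpha_w^+$, and $\alpha_w^\pm=(1+O(M^{-1+o(1)}))s_w$. Substituting into $G_v^\pm$ proves the first claim.

We have also shown that, up to an event of probability $M^{-\omega(1)}$, whether $v$ is open is determined by the clocks in its ball. All but a $D^{-\Omega(1)}$ fraction of pairs of vertices are tree-like and have disjoint balls. This proves the second claim.
\end{proof}

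\section{Tracking the process to its end}\label{sec:end}

We treat two cases together. In the \emph{gap case}, $\lambda_{\min}(P)\ge-\frac12+c$ and $V$ forms a single class; this includes every $r\ge4$. In the \emph{Latin case} there are three classes $V_1,V_2,V_3$. For functions on $Q_0$, let $\avg$ denote the average and put $\|f\|=(\avg f^2)^{1/2}$.

We will define a time $\tau_2\in[\tau_1,1]$ and a reference trajectory $\bar s$, constant on classes, with $\bar s(0)=0$ and the following properties.
\begin{enumerate}
\item[(F1)] $\bar s_v'=\exp(-\tau-\bar\lambda_v)$, where $\bar\lambda_v$ is a polynomial of degree $k$ in the class values of $\bar s$, whose coefficients of degree $j$ are nonnegative and $O(Y^jL^{1-j})$.
\item[(F2)] $\bar s$ satisfies \eqref{eq:apriori}.
\item[(F3)] $Y\bar s(\tau_2)=O(\log M)$ and $Y(\bar s(\tau_2)-\bar s(\tau_1))=O(\log^2L)$.
\item[(F4)] On $[0,\tau_2]$ the residual $\beta=\lambda(\bar s)-\bar\lambda$ has $\|\beta\|=\tO(\delta_0)$. In the Latin case also $\|\tP\beta\|=\tO(1/M)$.
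\end{enumerate}
Put $\Phi(X)=p\int_{x_0}^Xe^{z^k}dz$. Then $\Phi(x)=\tau\le\Phi'(x)$ and $\Phi''/\Phi'=\tO(1)$, so for $x\le x_1$,
\begin{equation}\label{eq:Phi}
\Phi(X)=(1+\tO(\delta))\tau\quad\text{implies}\quad X=x+\tO(\delta).
\end{equation}

\subsection*{The reference trajectory in the gap case}

Define $X(\tau)$ by $\Phi(X)=1-e^{-\tau}$. Let $\bar s=(X-x_0)/M$, $\bar\lambda=X^k-x_0^k$ and $\tau_2=1$. Then (F1) holds, and \eqref{eq:Phi} gives (F2). We have $pe^{X(1)^k}=\Theta(x_0^{k-1})$, which gives (F3) and $\bar s'(1)=O(1/Y)$. Finally $\beta=\sum_j\binom kj(X-x_0)^jy_j$, which gives (F4).

\subsection*{The reference trajectory in the Latin case}

Here $k=2$ and $p=n^{-1/2}$. We use $\{i,j,l\}=\{1,2,3\}$. The function $\sigma(x_0)$ takes a constant value $\sigma_i$ on $V_i$. Its mean $\bar\sigma$ is the final value of a martingale with jumps at most $p$ and variance rate $O(p)$, so w.h.p.\ $\bar\sigma=\tO(\sqrt p)\le1/M$. Put $\xi_i=-2(\sigma_i-\bar\sigma)$. The matrix $P$ acts as $-1/2$ on class functions of mean zero. So \eqref{eq:sigma} gives
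\[
\xi_i=\delta_0\Big(G_i-\frac{G_1+G_2+G_3}3\Big),\qquad G_i=\sqrt p\int_0^{x_0}\sqrt q\sum_{w\in V_i}d\mathsf m_w .
\]
These three martingales have jumps at most $\sqrt p$ and never jump together. Each has predictable quadratic variation $p\int_0^{x_0} q\eps|Q\cap V_i|\,dz$, which tends in probability to $\int_0^\infty e^{-z^2}dz=\sqrt\pi/2$. By the martingale central limit theorem, under the unconditioned law,
\begin{equation}\label{eq:clt}
(G_1,G_2,G_3)\text{ converges in distribution to three independent }N(0,\sqrt\pi/2)\text{ variables}.
\end{equation}
Relabel the classes so that $\xi_1>\xi_2>\xi_3$. We may assume that all differences $|\xi_i-\xi_j|/\delta_0$ lie in $[1/\log L,\log L]$, as this holds w.h.p.

Let $X_i(\tau)$ solve $X_i'=p^{-1}\exp(-\tau-X_jX_l)$ with $X_i(0)=x_0+\xi_i$. Put
\[
M_i=p^{-1}e^{-X_j(0)X_l(0)}=M\big(1+x_0\xi_i+\tO(1/M)\big),\qquad\bar s_i=(X_i-X_i(0))/M_i .
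\]
Then (F1) holds with
\begin{equation}\label{eq:lambar}
\bar\lambda_i=M_jX_l(0)\,\bar s_j+M_lX_j(0)\,\bar s_l+M_jM_l\,\bar s_j\bar s_l .
\end{equation}

To solve the system put $\theta_i=x_0(X_i-x_0)$ and $\varphi_i=e^{-\theta_i}$. Then
\[
\varphi_i'=-Ye^{-\tau}\varphi_1\varphi_2\varphi_3\exp(-\theta_j\theta_l/x_0^2),
\]
and the order $\varphi_1<\varphi_2<\varphi_3$ persists by uniqueness of solutions. While $\theta_1\le\log M$ the last factor is $1+o(1)$. Using $|\theta_i-\theta_j|\le|\varphi_i-\varphi_j|/\varphi_1$, we get $|(\log|\varphi_i-\varphi_j|)'|=O(L^{-1}\log M)\,\theta_1'$. This integrates to $o(1)$, so in this range
\begin{equation}\label{eq:cons}
\varphi_j-\varphi_1=(1+o(1))\,x_0(\xi_1-\xi_j)\qquad(j=2,3).
\end{equation}
In particular $\theta_1'\ge L$ in this range while $\tau\le1$. So $\theta_1$ reaches $\frac12\log M+\log^2L$ at a time $\tau_2=o(1)$. At that time $\varphi_1=\delta_0L^{-\omega(1)}$, and hence
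\begin{equation}\label{eq:winner}
\bar s_1'(\tau_2)=(1+o(1))\,x_0^2(\xi_1-\xi_2)(\xi_1-\xi_3),\qquad\bar s_2'(\tau_2),\ \bar s_3'(\tau_2)\le L^{-\omega(1)}/M .
\end{equation}

Let $\tau\le\tau_1$. As long as $\varphi_1\ge\delta_0/(2\delta)$, \eqref{eq:cons} gives $X_i-X_j=\tO(\delta)$. The mean $\bar X$ of the $X_i$ then has $\Phi(\bar X)=(1+\tO(\delta))\tau$, so $X_i=x+\tO(\delta)$ by \eqref{eq:Phi}. This gives $\varphi_1=(1+o(1))\delta_0/\delta$, so by continuity these estimates hold up to $\tau_1$. This proves (F2). It also gives $\theta_i(\tau_1)=\frac12\log(M/L^b)+o(1)$, which implies $\tau_1<\tau_2$ and (F3).

For (F4), note that for $v\in V_i$ the polynomial $\lambda_v(\bar s)$ has the form \eqref{eq:lambar}, with coefficients $2M(R_1\mathbf 1_{V_j})(v)$, $2M(R_1\mathbf 1_{V_l})(v)$ and $Z_2(v)$. As $M\bar s=O(1)$, the bounds on $E_1$, $y_2$ and the class sizes give $\|\beta\|=\tO(\delta_0)$.

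For any $f$, the function $\tP f$ depends only on the three class means of $f$, through a matrix that converges to an invertible one. So it remains to show that the class means of the coefficients agree with \eqref{eq:lambar} up to relative error $\tO(1/M)$. For $h=1,2$, Theorem~\ref{thm:track} and $y_h-g_h=\tO(\delta_0)$ give $\|\tP^2(y_h-g_h)\|=\tO(1/M)$. Hence the class means of $y_h$ are those of $g_h$, up to $\tO(1/M)$.

Let $n_i=|Q_0\cap V_i|$. Let $\cH_0$ have $t$ triples, and $t_{ij}$ pairs between $V_i$ and $V_j$. Write $\doteq$ for equality up to relative error $\tO(1/M)$. Evaluating $g_2$ and $g_1$ from \eqref{eq:sigma}, we have shown
\[
t/n_i\doteq M^2(1-x_0\xi_i),\qquad(t_{ij}+t_{il})/n_i\doteq M\big(2x_0-(1+x_0^2)\xi_i\big).
\]
The first relation says $t/n_i\doteq M_jM_l$. Eliminating $n_i$ and using $\sum\xi_i=0$ gives $t_{ij}\doteq(t/M)(x_0+(1-x_0^2)\xi_l)$. Therefore $t_{ij}/n_i\doteq M(x_0+\xi_l+x_0^2\xi_j)\doteq M_jX_l(0)$, as required.

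\subsection*{Comparison with the process}

Put $\cE(\tau)=M\avg\big(|s-\bar s|+|s'-\bar s'|\big)$.

\begin{lemma}\label{lem:stab}
In both cases $\cE(\tau_2)\le M^{-\Omega(1)}$.
\end{lemma}

\begin{proof}
\emph{Up to time $\tau_1$.} Regard $\psi=M(s-\bar s)$ as a function of $x$. For tree-like $v$, Lemma~\ref{lem:cavity}, \eqref{eq:apriori} and (F2) give $\lambda_v(s)-\bar\lambda_v=\tO(\delta)$. Hence
\[
\frac{d\psi_v}{dx}=\frac{q_0}{q}(s_v'-\bar s_v')=-(1+\tO(\delta))(\lambda_v(s)-\bar\lambda_v)+O(M^{-1+o(1)}).
\]
At the other vertices both sides are at most $L^{O(1)}$, so they contribute $D^{-\Omega(1)}$ in norm. Expanding each product and using \eqref{eq:apriori} and (F2), we find that $\lambda(s)-\lambda(\bar s)$ is within $\tO(\delta)\|\psi\|$ in norm of $\sum_jj\binom kj(x-x_0)^{j-1}R_j\psi$. Replace $R_j$ by $x_0^{k-j}\tP$ and apply the binomial theorem. This gives
\begin{equation}\label{eq:lin}
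\frac{d\psi}{dx}=-kx^{k-1}\tP\psi-\beta+\zeta,\qquad\|\zeta\|\le\tO(\delta)\|\psi\|+\delta M^{-1/2+o(1)}.
\end{equation}
Let $\mu=-\lambda_{\min}(P)$. The linear part amplifies norms from time $z$ to time $x$ by at most $(\eps(x)/\eps(z))^{\mu+o(1)}$. By Gr\"onwall's inequality the term $\tO(\delta)\|\psi\|$ costs only a constant factor. In the gap case we conclude that $\|\psi\|\le M^{\mu-1/2+o(1)}\le M^{-c+o(1)}$.

In the Latin case $\mu=1/2$. By (F4), the function $\psi+\int_{x_0}^x\beta\,dz$ satisfies \eqref{eq:lin} without the term $-\beta$. Its source at time $z$ is $\delta(z)M^{-1/2+o(1)}$, which is amplified by $M^{o(1)}\delta(x)/\delta(z)$. So $\|\psi\|\le M^{-1/2+o(1)}$.

At $x_1$ we have $M(s'-\bar s')=L^b\,d\psi/dx$. Thus $\cE(\tau_1)\le M^{-\Omega(1)}$ in both cases.

\emph{After time $\tau_1$.} Now $s,s',\bar s,\bar s'$ are all at most $L^{O(1)}/M$. By (F3) we can split $[\tau_1,\tau_2]$ into $O(\log^2L)$ intervals, on each of which $Y\bar s$ increases by at most $1$ in every class. Let $I=[t,t']$ be one of them and put $B=1+Y\max_v\bar s_v'(t)$. By (F1) and (F3), $\bar\lambda$ changes by $O(1)$ on $I$. So $\bar s'$ changes by a bounded factor, and $B|I|=O(1)$.

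Call $v$ \emph{good} if it is tree-like and $|s_v-\bar s_v|+|s_v'-\bar s_v'|\le1/Y$ at time $t$. The fraction of other vertices is at most $L\cE(t)+D^{-1/(2k)}$. Since $s_v'$ is nonincreasing, a good vertex has $s_v'\le B/Y$ and $s_v=O(Y^{-1}\log M)$ throughout $I$. By \eqref{eq:Z}, edges with only good vertices contribute $O(Y)\avg|s-\bar s|$ to $\avg|\lambda(s)-\lambda(\bar s)|$. The edges at any other vertex contribute at most $L^{O(1)}/|Q_0|$. For good $v$, Lemma~\ref{lem:cavity} gives $|s_v'-\bar s_v'|=O(B/Y)\big(|\lambda_v(s)-\bar\lambda_v|+M^{-1+o(1)}\big)$. With (F4) we obtain, on $I$,
\[
M\avg|s'-\bar s'|\le O(B)\,M\avg|s-\bar s|+L^{O(1)}\big(\cE(t)+\delta_0\big).
\]
Gr\"onwall's inequality gives $\cE(t')\le L^{O(1)}(\cE(t)+\delta_0)$. The total loss over all intervals is $\exp(O(\log^3L))=M^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
A vertex chosen after $x_0$ is either chosen or open at $\tau=1$. By Lemma~\ref{lem:stab}, the expected number of such vertices is $|Q_0|\,O(Y^{-1}\log M+M^{-1-\Omega(1)})=o(Np)$. Also $|S(x_0)|=Np(x_0+o(1))$, and $x_0=(L/k-\log M)^{1/k}=(L/k)^{1/k}+o(1)$. Markov's inequality completes the proof.
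\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:latin}]
We have $n_i=(1+o(1))M\sqrt n$ and $x_0^2=(\frac12+o(1))\log n$. By Lemma~\ref{lem:stab}, (F3), \eqref{eq:winner} and Markov's inequality, w.h.p.\ at time $\tau_2$ we have $|S|=O(\sqrt{n\log n})$ and $|Q\setminus V_1|\le\sqrt nL^{-\omega(1)}$. By the variance bound in Lemma~\ref{lem:cavity}, w.h.p.\ also
\[
|Q\cap V_1|=(1+o(1))\,\tfrac12\sqrt n\log n\,(G_1-G_2)(G_1-G_3).
\]
A vertex of $Q\cap V_1$ can be closed later only by an edge inside $S\cup Q$ that contains an open vertex outside $V_1$. By Theorem~\ref{thm:track} at time $x_1$, each open vertex lies in at most $L^{O(1)}$ edges inside $S\cup Q$. So all but $o(\sqrt n)$ vertices of $Q\cap V_1$ are eventually chosen. The theorem follows from \eqref{eq:clt}.
\end{proof}

\section{Hypergraphs with larger codegrees}\label{sec:poly}

We prove Theorem~\ref{thm:poly}. Let $m\to\infty$ and $\kappa=m^{-2}$. Consider three counters $S_1,S_2,S_3$ starting at $0$. In each round pick $i$ uniformly, and increase $S_i$ by $1$ with probability $\exp(-\kappa S_jS_l)$.

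\begin{lemma}\label{lem:urn}
There is an absolute constant $C$ such that w.h.p.\ the product of the two smallest counters never exceeds $Cm^2\log m$.
\end{lemma}

\begin{proof}
Fix a pair $\{i,j\}$ and put $Z=S_i-S_j$ and $h=\kappa S_l$. A \emph{step} is an increase of $S_i$ or $S_j$, and its \emph{weight} is the current $h$. It is \emph{backward} if it increases $\min(S_i,S_j)$. The product in the lemma increases only at a backward step of some pair, and then by the weight of that step divided by $\kappa$. So it suffices to show that w.h.p.\ the backward steps have total weight $O(\log m)$.

A step changes $Z$ by $\pm1$ with probabilities $e^{\pm hZ/2}/(2\cosh(hZ/2))$. Let $A$ be the sum of $h/4+\log\cosh(hZ/2)$ over past steps, evaluated just before each step. Then $\exp(A-hZ^2/4)$ has zero expected change in a step, and does not increase when $h$ does. It is a nonnegative supermartingale, so w.h.p.\ $hZ^2/4\ge A-\log m$ at all times; we stop if this fails. Once $A\ge2\log m$, we have $h\ge\kappa$ and $h|Z|/2\ge z:=\sqrt{hA/2}$. Each step then increases $A$ by $\Omega(\min(z^2,z))$. As $A$ and $z$ are nondecreasing, there are four successive phases.
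\begin{enumerate}
\item $A<2\log m$. Steps of weight at most $8\log m$ have total weight $O(\log m)$. A heavier step ends the phase, and is backward with probability at most $m^{-8}$.
\item $A\ge2\log m$ and $z<1$. Here $h\le1$ and $A\le2m^2$, and each step multiplies $A$ by $1+\Omega(h)$. The total weight is $O(\log m)$.
\item $A\ge2\log m$ and $1\le z<2\log m$. Here $h\le2z$. Each step increases $z^2$ by $\Omega(hz)$, and so increases $z$ by $\Omega(h)$. The total weight is $O(\log m)$.
\item $A\ge2\log m$ and $z\ge2\log m$. Each step increases $z$ by $\Omega(\kappa)$, and is backward with probability at most $e^{-2z}$. The expected number of backward steps is $O(m^{-2})$.\qedhere
\end{enumerate}
\end{proof}

Take $C$ to be an integer, fix an integer $K>\max\{4(C+10),(C+2)/\gamma\}$, and put $n=m^K$. Let $V_1,V_2,V_3$ be copies of $\mathbb Z_n$. Translation by $(1,1,1)$ splits $V_1\times V_2\times V_3$ into $n^2$ orbits. Form $\cH$ by including each orbit independently with probability $1-e^{-\kappa}$.

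Each orbit is a perfect matching, so $\cH$ is exactly regular. By the Chernoff and bounded differences inequalities, w.h.p.\ $D=(1+o(1))n^2/m^2$, $\Delta_2\le2n/m^2$ and $\Gamma\le2n^2/m^4$. So the hypotheses of Theorem~\ref{thm:BB} hold with $c=1/(4K)$, and $N(\log N/D)^{1/2}=O(m\sqrt{\log m})\le N^\gamma$.

Run the algorithm by sampling uniform vertices with replacement and accepting those that are open. Expose an orbit only when it is needed. W.h.p.\ the first $m^{C+10}$ samples are distinct and, for each two classes, all differences between a sample in one and a sample in the other are distinct. On this event, two triples in one orbit whose members in two given classes are all samples must be equal. In particular each acceptance test uses distinct unexposed orbits. So in these rounds the counts $|S\cap V_i|$ can be coupled with the counters of Lemma~\ref{lem:urn}, to agree w.h.p.

By that lemma, some class always accepts with probability at least $m^{-C}$. Hence w.h.p.\ at the end of these rounds, after relabeling, $S_1\ge m^5$ and $1\le S_2S_3\le Cm^2\log m$. (The lower bound holds because w.h.p.\ the first sample from each class is accepted.) By the same property of orbits, the unsampled vertices of any one class $V_i$ are now open independently, each with probability $\exp(-\kappa S_jS_l)$. For $i=2,3$ this is at most $e^{-m^3}$, so w.h.p.\ these classes contain no open vertex. In $V_1$ there are w.h.p.\ at least $nm^{-C}/2\ge N^{1-\gamma}$ open vertices. No edge has two vertices in $V_1$, so all of them are eventually chosen.

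These statements hold w.h.p.\ over $\cH$ and the algorithm together. By Markov's inequality some fixed $\cH$ has all the required properties. \qed

\medskip
Two questions remain for linear $3$-uniform hypergraphs. We do not know whether the upper bound in Theorem~\ref{thm:main}(b) can be lowered to $O(ND^{-1/2}\log D)$ in probability, which would match Theorem~\ref{thm:latin}. We also have not determined the final size of the triangle-free process inside $K_{n,n,n}$, where $\lambda_{\min}(P)=-1/2$. The heuristic of Section 3 suggests the order $n^{3/2}\log n$.

\end{document}
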